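\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\ov}{\operatorname{ov}}

\begin{document}

\title[Uniform $L^p$ bounds for lattice points on circles]{Uniform $L^p$ bounds for lattice points on circles\\ for all $p<10$}
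\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be the set of lattice points on a circle or an ellipse centered at the origin. We prove that
\[
\Big\|\sum_{\xi\in P}a_\xi e^{2\pi i\xi\cdot\mathbf x}\Big\|_{L^p(\T^2)}\ll_p\Big(\sum_{\xi\in P}|a_\xi|^2\Big)^{1/2},\qquad p<10.
\]
This establishes Bourgain's conjecture on eigenfunctions of flat two-dimensional tori for $p<10$. Arguments that use only curvature stop at $p=6$. As a second application, every set of $N$ rational points on the unit circle has four-fold additive energy $O(N^4)$ and five-fold additive energy $O_\e(N^{5+\e})$. The main new tool is an $L^{10}$ decoupling inequality, with sharp exponent, for slowly branching subsets of the parabola over $\Q_q$, where $q$ is a large prime.
\end{abstract}

\maketitle

\section{Introduction}

Let $Q$ be either a positive definite real quadratic form in two variables, or the form $Q(\xi)=\xi_1\xi_2$. For $m\ne0$ consider the finite set
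\[
P(Q,m):=\{\xi\in\Z^2:Q(\xi)=m\}.
\]
When $Q(\xi)=|\xi|^2$ we call this set $P_m$. The $k$-fold energy of a finite $P\subset\R^2$ is
\[
J_k(P):=\#\{(\xi_1,\dots,\xi_{2k})\in P^{2k}:\xi_1+\dots+\xi_k=\xi_{k+1}+\dots+\xi_{2k}\}.
\]

Bourgain \cite{Bou13} conjectured that for trigonometric polynomials with spectrum in $P_m$, the $L^p$ norm is comparable to the $L^2$ norm for every finite $p$, uniformly in $m$. This would give $J_k(P)\ll_k|P|^k$ for all $P\subset P_m$, which is the number of diagonal solutions. We prove the conjecture for $p<10$.

\begin{theorem}\label{thm:main}
For every $2\le p<10$ there is a constant $C_p$ such that, for all $Q,m$ as above and all complex coefficients $a_\xi$,
\begin{equation}\label{eq:main}
\Big\|\sum_{\xi\in P(Q,m)}a_\xi e^{2\pi i\xi\cdot\mathbf x}\Big\|_{L^p(\T^2)}\le C_p\Big(\sum_\xi|a_\xi|^2\Big)^{1/2}.
\end{equation}
\end{theorem}

For circles, the case $p=4$ is due to Cooke \cite{Coo71} and Zygmund \cite{Zyg74}. The sixth moment arose in the work of Krishnapur, Kurlberg and Wigman \cite{KKW13} on arithmetic random waves, and Bombieri and Bourgain \cite{BB15} proved $J_3(P_m)\ll|P_m|^{7/2}$. Cushman, Demeter and Wu \cite{CDW26} obtained $J_3(P)\ll_\e|P|^{3+\e}$ for finite subsets of any strictly convex curve. They also proposed looking for exponential sum estimates that decoupling \cite{BD15} cannot give, and this was our starting point.

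Since then, Li and Yung \cite{LY26} have proved \eqref{eq:main} for circles at $p=6$ with the loss $(\log|P_m|)^{1/6}$. The strongest results we know of in the literature are those of Xie and Zhang \cite{XZ26}. They prove a uniform weak $L^6$ bound, and hence \eqref{eq:main} for circles when $p<6$. For the full circle with equal coefficients, they also prove $J_3(P_m)\ll|P_m|^3$ and $J_k(P_m)\ll|P_m|^{2k-3-\delta}$ for $k\ge4$ and some $\delta>0$.

The exponent $6$ is a barrier for every argument that applies to all convex curves. For the lattice points on the parabola, \eqref{eq:main} fails by a logarithm at $p=6$ and by a power for $p>6$; see \cite{Bou93} and the sharp results in \cite{DFGGL26,LY26}. Our proof distinguishes the circle from the parabola at a single large prime, where the circle degenerates into two lines. The exponent $10$ is sharp for the local inequality that we prove at this prime, and we do not settle the conjecture for $p\ge10$.

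\subsection{Applications}
We record three consequences.

\subsubsection{Eigenfunctions on flat tori}
After a linear change of variables, a nonconstant Laplace eigenfunction on $\R^2/\Lambda$ has spectrum in some $P(Q,m)$.

\begin{corollary}
Let $2\le p<10$. Every Laplace eigenfunction $\varphi$ on every flat two-dimensional torus of area one satisfies $\|\varphi\|_p\le C_p\|\varphi\|_2$.
\end{corollary}

\subsubsection{Higher energies of rational points on the circle}

\begin{corollary}\label{cor:energy}
Let $P$ be a subset of some $P_m$, or a finite set of rational points on one of the curves $\xi_1^2+\xi_2^2=1$, $\xi_1\xi_2=1$. Then
\[
J_3(P)\ll|P|^3,\qquad J_4(P)\ll|P|^4,\qquad J_k(P)\ll_\e|P|^{2k-5+\e}\quad(k\ge5).
\]
\end{corollary}

\begin{proof}
Clear denominators and let $f=\sum_{\xi\in P}e^{2\pi i\xi\cdot\mathbf x}$, so that $J_k(P)=\|f\|_{2k}^{2k}$. For $k=3,4$ apply \eqref{eq:main}. For $k\ge5$ use $\|f\|_{2k}^{2k}\le|P|^{2k-p}\|f\|_p^p$ with $p$ close to $10$.
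\end{proof}

The bounds for $k=3,4$ are optimal, and the bound for $k=5$ is optimal apart from $\e$. None of them depends on the radius or on the heights of the points.

\subsubsection{Sums of rational numbers and of their reciprocals}
Write $kA$ for the $k$-fold sumset of $A$, and $A^{-1}=\{1/a:a\in A\}$. Corollary \ref{cor:energy} for $P=\{(a,1/a):a\in A\}$ and the Cauchy--Schwarz inequality give the following.

\begin{corollary}
For every finite $A\subset\Q\setminus\{0\}$,
\[
|4A|\,|4A^{-1}|\gg|A|^4,\qquad|5A|\,|5A^{-1}|\gg_\e|A|^{5-\e}.
\]
\end{corollary}

\subsection{Key ideas and outline of the argument}\label{sec:outline}
Suppose that the best constant in \eqref{eq:main} is very large, and let $f$ be an extremizer. There is then a very large prime $q$ such that, over $\Q_q$, the frequencies of $f$ are points $(x,1/x)$ with $|x|_q$ not constant. The Euler--Lagrange equation forces the two branches of this hyperbola to interact. We deduce that, down to a fine scale, $f$ is essentially supported on a number $M$ of $q$-adic arcs that does not depend on $q$. Hence we may take $q\ge M$. Nothing of this kind happens for the integer parabola, which is well distributed modulo large primes.

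The model for such a configuration is the set of points $(t,t^2)$ with
\begin{equation}\label{eq:example}
t=c_0+c_1q+\dots+c_{n-1}q^{n-1},\qquad0\le c_j<L.
\end{equation}
There are $M=L^n$ points. The number $t$ has $n$ digits of size $L$, while $t^2$ has about $2n$ digits of size about $L^2$. So the $k$-fold sums take $O_{k,n}(M^5)$ values, and the exponential sum $F$ over these points has $\int|F|^p\gg_{p,n}M^{p-5}$. This exceeds $M^{p/2}$ precisely when $p>10$.

Our first key estimate (Theorem \ref{thm:dec}) says that nothing worse can happen. If $F=\sum F_\sigma$ is a sum over $M\le q$ arcs, and the tree of arcs has branching numbers $M^{o(1)}$, then
\begin{equation}\label{eq:key1}
\int|F|^{10}g^{-4}\le M^{o(1)}\int g,\qquad g=\sum_\sigma|F_\sigma|^2.
\end{equation}
By \eqref{eq:example}, the exponent $10$ cannot be increased.

To prove \eqref{eq:key1} we show, in terms of entropy, that constructive interference by a factor $e^\Gamma$ occupies a proportion at most $e^{-5\Gamma}$ of a typical wave packet. Orthogonality across the packet accounts for $e^{-\Gamma}$. A branching at depth $e$ and an interference at depth $a>e$ together restrict the digit $e+a$ along the packet. We measure this restriction by the Szemer\'edi--Trotter theorem in $\F_q^2$, recently proved by Lewko \cite{Lew26} and independently by Miao and Xie \cite{MX26}. When the branching or the interference is bounded, we use instead that $\F_q$ has no nontrivial proper subgroups. A random matching of the depths $e$ with the depths $a$ then gives the remaining factor $e^{-4\Gamma}$.

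Our second key estimate (Proposition \ref{prop:second}) removes the hypothesis on the branching numbers. It shows that large branching is only relevant in the presence of a sudden jump of a certain martingale, and that such jumps rarely occur in many well separated arcs at once.

Several ingredients come from earlier work. Lemma \ref{lem:flat} is a $q$-adic variant of the flat decoupling for cones in \cite{CDW26}; compare \cite{DFGGL26,XZ26}. Splitting the frequencies by their valuation at a prime goes back to Chang \cite{Cha03}, and is used for the full circle in \cite{XZ26}. Lemma \ref{lem:sep} is the basic step of Wooley's efficient congruencing \cite{Woo12}. The rule \eqref{eq:law} is a probabilistic form of the pruning in the high-low method \cite{GMW24}. The treatment of bounded branching is inspired by the work of Hochman \cite{Hoc14} and Orponen \cite{Orp24} on regular fractals. Mean values and decoupling for sets with restricted digits were studied in \cite{Big21,CDG20,DF26}.

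Section \ref{sec:prelim} contains the preliminaries, Sections \ref{sec:first} and \ref{sec:second} the two key estimates, and Section \ref{sec:main} the proof of Theorem \ref{thm:main}. Apart from classical facts, the only result we quote is Theorem \ref{thm:ST}.

\bigskip

\noindent{\bf Notation.}
Both $A\ll B$ and $A=O(B)$ mean $|A|\le CB$, and subscripts list the parameters on which $C$ depends. We put $x_+=\max(x,0)$ and $\E[Z;\mathcal E]=\E[Z\Id_{\mathcal E}]$. For discrete random variables $u,v$, the symbol $\PP(u\mid v)$ denotes the conditional mass function evaluated at $(u,v)$, which is itself a random variable.

\section{Preliminary results}\label{sec:prelim}

\subsection{Elementary $q$-adic geometry}
Let $q$ be an odd prime, and let $\chi$ be an additive character of $\Q_q$ with kernel $\Z_q$. Let $\psi(t)$ be $t^2$ or $t^2/(1+qt)$. For $s,t\in\Z_q$,
\begin{equation}\label{eq:psi}
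|\psi'(t)-\psi'(s)|_q=|t-s|_q,\qquad|\psi(t)-\psi(s)-\psi'(s)(t-s)|_q\le|t-s|_q^2.
\end{equation}
A \emph{cap of depth $e$} is a coset $\tau$ of $q^e\Z_q$ in $\Z_q$. Its \emph{children} are the $q$ caps of depth $e+1$ inside it. Fix $t_\tau\in\tau$ and put $y_\tau=\psi'(t_\tau)$.

We work on the finite group $G=(q^{-N}\Z_q/\Z_q)^2$ with its uniform probability measure. For $0\le a,b\le N$ define the subgroup
\[
T_\tau(a,b)=\{z\in G:|z_1+y_\tau z_2|_q\le q^a,\ |z_2|_q\le q^b\}.
\]
We will constantly use the following consequence of \eqref{eq:psi}. If $\tau$ has depth $e$, then
\begin{equation}\label{eq:tubes}
T_\sigma(a,b)=T_\tau(a,b)\qquad\text{whenever }\sigma\subset\tau\text{ and }b\le a+e.
\end{equation}

\begin{definition}
Let $\sigma$ have depth $n\le N/2$. A function $F_\sigma$ on $G$ is \emph{adapted} to $\sigma$ if
\[
F_\sigma(z+h)=\chi\big(h\cdot(t_\sigma,\psi(t_\sigma))\big)F_\sigma(z)\qquad\text{for all }h\in T_\sigma(n,2n).
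\]
\end{definition}

By \eqref{eq:psi}, the characters $\chi(z\cdot(t,\psi(t)))$ with $t\in\sigma$ are adapted to $\sigma$, and a function adapted to $\sigma$ is adapted to each cap containing $\sigma$. The modulus $|F_\sigma|$ is invariant under $T_\sigma(n,2n)$. Multiplying $F_\sigma$ by a function with this invariance preserves adaptedness.

Define
\[
\Av_ah(z)=\frac1q\sum_{j=0}^{q-1}h\big(z+(jq^{-a-1},0)\big).
\]
If $h$ is invariant under $T_\tau(a,b)$, this is the average of $h$ over $z+T_\tau(a+1,b)$. Suppose that $\tau$ has depth $a$ and that $F_{\tau'}$ is adapted to $\tau'$ for each child $\tau'$. The $j$-th shift multiplies $F_{\tau'}(z)$ by $\chi(jq^{-a-1}t_{\tau'})$, and these factors are orthogonal as functions of $j$. Hence
\begin{equation}\label{eq:orth}
\Av_a\Big|\sum_{\tau'}F_{\tau'}\Big|^2=\sum_{\tau'}|F_{\tau'}|^2.
\end{equation}

\begin{lemma}\label{lem:plane}
Let $\tau$ have depth $e$. Call a coset of $T_\tau(a+1,a+e+1)$ a \emph{plane}, and call the $q^2$ cosets of $T_\tau(a,a+e)$ inside it its \emph{points}. One can label the points by $(u,v)\in\F_q^2$ and the children $\tau'$ of $\tau$ by $y\in\F_q$ so that the cosets of $T_\tau(a+1,a+e)$ are the lines $v=\mathrm{const}$, and the cosets of $T_{\tau'}(a,a+e+1)$ are the lines $u+yv=\mathrm{const}$.
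\end{lemma}

\begin{proof}
Translate the plane to the origin, and reduce modulo $q$ the quantities $u=q^{a+1}(z_1+y_\tau z_2)$, $v=q^{a+e+1}z_2$ and $y=q^{-e}(y_{\tau'}-y_\tau)$.
\end{proof}

\subsection{Relative entropy}
Let $\PP,\PP'$ be probability measures on a finite set, with expectations $\E,\E'$. We call $Z=\log(\PP/\PP')$ a \emph{log-ratio}. Its mean $\E Z\ge0$ is the relative entropy. Since $\E e^{-Z}\le1$, we have $\E Z\ge\E(Z-1+e^{-Z})$, and therefore
\begin{equation}\label{eq:tail}
\E(Z-1)_+\le\E Z,\qquad\E[\,|Z|;|Z|\ge c\,]\ll_c\E Z\quad(c>0).
\end{equation}
For $h\ge0$, Jensen's inequality gives
\begin{equation}\label{eq:DV}
\E\log h\le\E Z+\log\E'h.
\end{equation}
We also have the Hellinger bound $\sum(\sqrt\PP-\sqrt{\PP'})^2\le\E Z$. It implies that for $0\le h\le H$,
\begin{equation}\label{eq:hell}
\E h\le2\E'h+2H\,\E Z,\qquad\E'h\le2\E h+2H\,\E Z.
\end{equation}
We use conditional versions of these facts, the chain rule, and the convexity of relative entropy without further comment.

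\subsection{An incidence estimate for random points and lines}

\begin{theorem}[{\cite[Theorem 1]{Lew26}}]\label{thm:ST}
If $q$ is prime, then $m$ points and $n$ lines in $\F_q^2$ have at most $3(mn)^{2/3}+m+n+mn/q$ incidences.
\end{theorem}

The same bound holds for lines with weights in $[0,1]$ and total weight $n$. To see this, keep each line with probability equal to its weight and use concavity. If the lines through each of the $m$ points have weight at least $r\ge4\max(1,n/q)$, then the weighted number $I$ of incidences satisfies $m\le I/r$, and hence
\begin{equation}\label{eq:rich}
I\ll n^2/r^2+n.
\end{equation}

Now let $z$ be a random variable on a finite probability space. Let $w=(u,v)\in\F_q^2$ be a function of $z$, and let $y\in\F_q$ be another random variable, with law $\pi$. Let $\ell$ be the line through $w$ on which $u+yv$ is constant. We call $y$ its direction. Define
\begin{gather*}
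\rho=\log\big(q\,\PP(u\mid v)\big),\qquad\rho'=\log\big(q\,\PP(\ell\mid y)\big),\\
Z_1=\log\frac{\PP(w,y)}{\PP(w)\PP(y)},\qquad Z_2=\log\frac{\PP(\ell,v)}{\PP(\ell)\PP(v)},\qquad\cI=\E Z_1+\E Z_2.
\end{gather*}
Thus $\rho$ is a function of $w$, and $\rho'$ is a function of $\ell$. The pairs $(w,y)$ and $(\ell,v)$ determine each other, so
\begin{equation}\label{eq:rho}
\rho-\rho'=Z_2-Z_1.
\end{equation}
In the next lemma, $s$ measures how many directions pass through $w$, $m$ measures how sparse the lines are, and $X$ measures how sparse the points are on $\ell$.

\begin{lemma}\label{lem:local}
Let $A,H\ge1$ and $0<\delta,\eta<1$. Let $q\ge e^{2H}$ be a prime that is sufficiently large in terms of $A,\delta,\eta$. Let $d:\F_q\to\{0\}\cup[1,H]$ vanish at no more than one point. Suppose that the random variables $s,m,X$ satisfy the following.
\begin{enumerate}
\item We have $0\le s\le d(y)$. If $s>0$, then $\PP(y\mid z)\le1/2$. If $s>A$, then $\PP(y\mid z)\le4e^{-s}$, and every direction has probability at most $1/2$ given $z$.
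\item We have $0\le m\le\min(\rho'_+,H)$.
\item For every line $\ell_0$, every $V\subset\ell_0$ and every real $x$,
\[
\PP(w\in V,\ X\le x\mid\ell=\ell_0)\le e^x|V|/q.
\]
\end{enumerate}
Let $\cB$ be the event that $s>0$, $\rho'\ge\delta$ and $X<(4-\eta)\frac{sm}{s+m}+\frac1\eta$. Then
\[
\E[s(1+m);\cB]\le\eta\,\Pi+O_{A,\delta,\eta}(H\cI),\qquad\Pi:=\E[d(y)(1+\rho');\rho'\ge\delta].
\]
\end{lemma}

\begin{proof}
Put $Z=|Z_1|+|Z_2|$. By \eqref{eq:tail}, $\E[Z;Z\ge c]\ll_c\cI$. By \eqref{eq:rho}, for every event $\mathcal E$, every real $r$ and every $c>0$,
\begin{equation}\label{eq:swap}
\PP(\mathcal E,\ \rho\ge r+c)\le\PP(\mathcal E,\ \rho'\ge r)+O_c(\cI),
\end{equation}
and the same holds with $\rho$ and $\rho'$ exchanged. Let $A_1$ be large in terms of $A,\delta,\eta$.

\medskip

\emph{The part of $\cB$ where $s,m\ge A_1$.}
Let $\eta_0=\eta/1000$. Round $s$ and $m$ down to powers $E$ and $K$ of $1+\eta_0$, and put $t=\eta_0\min(E,K)\ge1$. Where $Z>t$ we have $s(1+m)\ll_\eta HZ$, so this event contributes $O_\eta(H\cI)$.

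Fix $E,K$, and let $\cB'$ be the corresponding part of $\cB\cap\{Z\le t\}$. On $\cB'$ we have $\rho\ge K/2$. Since $4sm\le(s+m)^2$, we also have $X\le x:=(1-\eta/5)(E+K)$ there. We claim that
\begin{equation}\label{eq:class}
\begin{split}
\PP(\cB')\ll{}&e^{-\eta_0E}\,\PP(d(y)\ge1,\ \rho'\ge K/4)\\
&+te^{-t}\,\PP(d(y)\ge E,\ \rho'\ge K/4)+e^{-t}\cI.
\end{split}
\end{equation}
Multiply \eqref{eq:class} by $4EK$ and sum over $E,K\in[A_1/2,H]$. If $A_1$ is large, the result is at most $\eta\Pi/2+O_\eta(H\cI)$. So it suffices to prove the claim.

Let $Y=\{d\ge E\}$ and $k=\lceil e^{(1-\eta_0)E}\rceil$. Let $Y_0$ consist of the $k$ elements of $Y$ with the largest values of $\pi$, or of all of $Y$ if $|Y|<k$. By (1),
\[
\PP(y\in Y_0,\ s\ge E\mid z)\le8ke^{-E}\,\PP(d(y)\ge1\mid z).
\]
Integrate over the $z$ with $\rho\ge K/2$ and use \eqref{eq:swap}. This bounds $\PP(\cB',\,y\in Y_0)$ by the right side of \eqref{eq:class}.

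We may now assume $\pi(Y\setminus Y_0)>0$. Put $\pi_0=\min_{Y_0}\pi$ and $k_1=k+\pi(Y\setminus Y_0)/\pi_0$, so that $k_1\pi_0\le\pi(Y)$. For $j\in\Z$, let $\cL_j$ be the set of lines with direction $y\in Y\setminus Y_0$ that satisfy $\rho'\ge K$ and $|\rho'-j|\le2t$. Give such a line the weight $\pi(y)/\pi_0\le1$. At most $qe^{-K}$ lines in each direction have $\rho'\ge K$, so $\cL_j$ has total weight at most $k_1qe^{-K}$. On $\cB'\cap\{y\notin Y_0\}$ we have $\ell\in\cL_{\lfloor\rho\rfloor}$.

Call a point $w$ \emph{rich} if the lines of $\cL_{\lfloor\rho(w)\rfloor}$ through it have weight at least $r=k_1e^{-2t}$. If $w$ is not rich, the inequality $Z_1\le t$ gives
\[
\PP(\cB',\ y\notin Y_0\mid w)\le e^tr\pi_0\le e^{-t}\pi(Y).
\]
These points contribute at most $e^{-t}\pi(Y)\PP(\rho\ge K/2)$. This is acceptable in \eqref{eq:class}, by \eqref{eq:hell} for $Z_1$ followed by \eqref{eq:swap}.

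Finally apply \eqref{eq:rich} to $\cL_j$ and the rich points with $\lfloor\rho\rfloor=j$. On weighted average over $\cL_j$, the proportion of a line occupied by these points is
\[
\ll\frac{k_1e^{-K}}{r^2}+\frac1q\ll e^{-(1-5\eta_0)(E+K)}.
\]
A line has probability $\pi(y)e^{\rho'}/q$. On $\cL_j$ this is proportional to its weight, up to a factor $e^{4t}$. Therefore (3) gives
\begin{align*}
\PP(\ell\in\cL_j,\ w\text{ rich},\ \lfloor\rho\rfloor=j,\ X\le x)&\ll e^{x+4t-(1-5\eta_0)(E+K)}\,\PP(\ell\in\cL_j)\\
&\le e^{-t}\,\PP(\ell\in\cL_j).
\end{align*}
Each line belongs to $O(t)$ of the sets $\cL_j$, and \eqref{eq:class} follows.

\medskip

\emph{The part of $\cB$ where $\min(s,m)<A_1$.}
Implicit constants may now depend on $A_1,\delta,\eta$. On this part, $X\le x:=4A_1+1/\eta$, and $s(1+m)$ is at most
\[
h(\ell):=\min\big(d(y)(1+\rho'),\,2A_1H\big)\Id_{\rho'\ge\delta},\qquad\E h\le\Pi.
\]
Let $V_0$ be the set of $v\in\F_q$ with $q\PP(v)\le8e^x/\eta$. Its complement has at most $\eta qe^{-x}/8$ elements, so by (3) the event $v\notin V_0$ contributes at most $\eta\Pi/8$. If $\PP(v\in V_0)\le\eta/8$, then \eqref{eq:hell} for $Z_2$ shows that the event $v\in V_0$ contributes at most $\eta\Pi/4+O(H\cI)$.

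It remains to treat the case $\PP(v\in V_0)>\eta/8$. Since $h\ll H$, it is enough to show that in this case
\begin{equation}\label{eq:flatcase}
\PP(s>0,\ \rho'\ge\delta)\ll\cI.
\end{equation}
For $j\ne0$ in $\F_q$, the numbers $e^{2\pi ijv/q}$ with $v\in V_0$ are distinct roots of unity, each taken with probability $O(1/q)$. As $q$ is large, no disc of a small fixed radius contains half of their mass. Hence $e^{2\pi ijv/q}$ has variance $\gg1$.

Let $\alpha_y(b)=\PP(u+yv=b\mid y)^{1/2}$, a unit vector in $\ell^2(\F_q)$. The Hellinger bounds for $Z_1$ and $Z_2$ give
\[
\sum_y\pi(y)\sum_{u,v}\Big(\sqrt{\PP(u,v)}-\sqrt{\PP(v)}\,\alpha_y(u+yv)\Big)^2\le2\cI,
\]
and hence
\[
\sum_{y\ne y'}\pi(y)\pi(y')\sum_{u,v}\PP(v)\big(\alpha_y(u+yv)-\alpha_{y'}(u+y'v)\big)^2\le8\cI.
\]
By Plancherel's theorem in $u$ and the variance bound, the inner sum is
\[
\gg\sum_{j\ne0}|\widehat\alpha_y(j)|^2\ge\tfrac12\|\alpha_y-q^{-1/2}\|_2^2\gg\PP(\rho'\ge\delta/3\mid y).
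\]
Let $y_0$ maximize $\pi$. Then $1-\pi(y)\ge1/2$ for $y\ne y_0$, so $\PP(y\ne y_0,\,\rho'\ge\delta/3)\ll\cI$. By \eqref{eq:swap}, $\PP(y\ne y_0,\,\rho\ge2\delta/3)\ll\cI$. Hypothesis (1) gives $\PP(s>0\mid z)\le2\PP(y\ne y_0\mid z)$. Since $\rho$ is a function of $z$, we get $\PP(s>0,\,\rho\ge2\delta/3)\ll\cI$. Another application of \eqref{eq:swap} proves \eqref{eq:flatcase}.
\end{proof}

\section{The first key estimate}\label{sec:first}

Let $\Sigma$ be a family of caps of the same depth $n\le N/2$, and let $F_\sigma$ be adapted to $\sigma$ for each $\sigma\in\Sigma$. For a cap $\tau$ of depth at most $n$ put
\[
F_\tau=\sum_{\sigma\subset\tau}F_\sigma,\qquad g_\tau=\sum_{\sigma\subset\tau}|F_\sigma|^2.
\]
We omit the subscript when $\tau=\Z_q$. We say that $(F_\sigma)$ \emph{has degree at most $L$ at $z$} if every cap of depth less than $n$ has at most $L$ children $\tau'$ with $g_{\tau'}(z)\ne0$.

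\begin{theorem}\label{thm:dec}
For every $\e>0$ there are $\kappa,M_0>0$ with the following property. Suppose that $q\ge M\ge M_0$ and $|\Sigma|\le M$, and that $(F_\sigma)$ has degree at most $M^\kappa$ at each point of $U\subset G$. Then
\[
\int_U|F|^{10}g^{-4}\le M^\e\int_Gg,
\]
where the integrand on the left is taken to be zero when $g=0$.
\end{theorem}

We prove this with $M^{O(\e)}$ in place of $M^\e$, for small $\e$. We choose, in this order, a large $A$, a small $\beta$, a small $\eta$, a small $\kappa$ and a large $M_0$. Each depends on $\e$ and on the previous choices. Put
\[
S=\log M,\qquad\delta=\e\beta,\qquad W=\beta S,\qquad H=A+\kappa S.
\]
In particular $H\le\e W$.

\subsection{A random point and a random cap}
Split each $F_\sigma$ according to the dyadic size $2^j$ of its modulus, and let $F^j,g^j$ be the resulting sums. Terms of modulus less than $g^{1/2}/M$ add up to at most $g^{1/2}$. Hence
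\[
|F|^{10}g^{-4}\ll g+S^{10}\sum_j|F^j|^{10}(g^j)^{-4}.
\]
We may therefore assume that each $|F_\sigma|$ takes values in $\{0\}\cup[1,2]$.

Let $\mathcal N=\int_U|F|^{10}g^{-4}$, which we may assume positive. Choose $z\in G$ with density $\mathcal N^{-1}\Id_U|F|^{10}g^{-4}$. Given $z$, choose caps $\Z_q=\tau_0\supset\tau_1\supset\dots\supset\tau_n=\sigma$ as follows. Suppose that $\tau_a=\tau$ has been chosen, with $F_\tau(z)\ne0$. For its children $\tau'$ put
\[
b_{\tau'}=\frac{|F_{\tau'}(z)|}{|F_\tau(z)|},\qquad\phi=\Big(\sum_{\tau'}b_{\tau'}^2\Big)^{-1}.
\]
Call step $a$ \emph{resonant} if $\phi>e^A$. Choose $\tau_{a+1}=\tau'$ with probability
\begin{equation}\label{eq:law}
\begin{cases}
\phi\,b_{\tau'}^2&\text{if the step is not resonant},\\
\min(\lambda b_{\tau'}^2,\,2b_{\tau'})&\text{if the step is resonant}.
\end{cases}
\end{equation}
Here $\lambda\ge\phi$ is the number that makes the sum equal to one. It exists because $\sum b_{\tau'}\ge1$.

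Let $p_a$ be the probability of the chosen child, and put $\Delta_a=\log(p_a/b_{\tau_{a+1}}^2)$. Call the step \emph{branching} if $p_a\le1/2$. At a nonresonant step $\Delta_a=\log\phi\le A$. At a resonant step every child has probability at most $2e^{-A/2}\le1/2$, and
\begin{equation}\label{eq:res}
e^{\Delta_a}\le\min(\lambda,\,4/p_a).
\end{equation}
Define
\[
\Delta=\E\sum_a\Delta_a=\E\log\frac{|F|^2\,\PP(\sigma\mid z)}{|F_\sigma|^2}\le3S,\qquad\Gamma=\E\log\frac{|F|^2}{g}\le S.
\]

Write $T(a,b)=T_\sigma(a,b)$. If $T\subset T'$ are subgroups determined by $\tau_e$, put
\[
r_e(T,T')=\log\Big([T':T]\ \PP\big(z+T\bigm|\tau_e,\,z+T'\big)\Big).
\]
Given $\tau_e$ and $z+T'$, this is a log-ratio with respect to the uniform measure. Let
\[
R_\sigma=\E\big[r_n(\{0\},T(n,2n))\bigm|\sigma\big]\ge0,\qquad R=\E R_\sigma.
\]

Let $\nu(z,\sigma)$ be the joint density of $(z,\sigma)$, and let $\bar\nu$ be its average over $z+T(n,2n)$. Then $R=\E\log(\nu/\bar\nu)$. Since $|F_\sigma|$ is invariant under $T(n,2n)$, we have $\E(|F_\sigma|^2/\bar\nu)\le\int g$. Also $\E\log(\nu/|F_\sigma|^2)=\Delta+4\Gamma-\log\mathcal N$. Jensen's inequality now gives
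\[
\log\mathcal N\le\log\int g+\Delta+4\Gamma-R.
\]
So Theorem \ref{thm:dec} will follow from
\begin{equation}\label{eq:goal}
R\ge\Delta+4\Gamma-O(\e S).
\end{equation}
In proving this we may assume $R\le7S$.

For $0\le b<2n$ put $a_b=\lfloor b/2\rfloor+1$ and
\[
X_b=r_n\big(T(a_b,b),\,T(a_b,b+1)\big).
\]
The chain rule along $T(a,2a)\subset T(a+1,2a)\subset T(a+1,2a+1)\subset T(a+1,2a+2)$ gives
\begin{equation}\label{eq:chain}
R=\sum_{a<n}\E\,r_n\big(T(a,2a),T(a+1,2a)\big)+\sum_{b<2n}\E X_b.
\end{equation}
We will show that, up to $O(\e S)$, the first sum is at least $\Delta$ and the second is at least $4\Gamma$.

\subsection{Orthogonality at a single step}
Let $\#\tau$ be the number of members of $\Sigma$ inside $\tau$. Put $c_a=\log(\#\tau_a/\#\tau_{a+1})$, so that $\sum_ac_a\le S$. Define $\Delta'_a=\Delta_a$ at nonresonant steps, and
\[
\Delta'_a=\min(\Delta_a,\ A/2+c_a,\ A/2+\kappa S)
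\]
at resonant steps. By \eqref{eq:res}, at a resonant step
\[
p_a(\Delta_a-\Delta_a')\le4e^{-A/2}(e^{-c_a}+M^{-\kappa}).
\]
At most $M^\kappa$ children can be chosen, so the sum of this over the children is at most $8e^{-A/2}$. Since $\E\sum_a\log(1/p_a)\le S$, the expected number of resonant steps is at most $2S$. Thus
\begin{equation}\label{eq:trunc}
\E\sum_a\Delta'_a\ge\Delta-\e S.
\end{equation}

Put also
\[
\Delta_a^0=\Delta_a\Id_{p_a>1/2},\qquad\omega_a=1-\frac{\max_{\tau'}|F_{\tau'}|^2}{\sum_{\tau'}|F_{\tau'}|^2},
\]
where $\tau'$ runs over the children of $\tau_a$. By \eqref{eq:law}, $\omega_a$ is at most the probability that step $a$ is branching, given $z$ and $\tau_a$.

For fixed $\tau_a\supset\tau_{a+1}$, these formulas define $\Delta'_a$ and $\Delta_a^0$ as functions on all of $G$, invariant under $T_{\tau_a}(a,2a)$. We set both equal to $-\infty$ where $F_{\tau_a}F_{\tau_{a+1}}=0$, and we set $\omega_a=0$ where all the $F_{\tau'}$ vanish.

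\begin{lemma}\label{lem:step}
For fixed $\tau_a\supset\tau_{a+1}$ we have
\[
\Av_a\,e^{(1-\e)\Delta_a'}\le e^{\e c_a},\qquad\Av_a\,e^{\Delta_a^0/\e}\le e^{C_1\omega_a},
\]
where $C_1$ depends only on $A$ and $\e$.
\end{lemma}

\begin{proof}
The shifts in $\Av_a$ preserve each $|F_{\tau'}|$, and we may assume $F_{\tau_{a+1}}\ne0$. By \eqref{eq:orth}, $\Av_a\phi=1$. If $c_a\le1$, then $e^{\Delta'_a}\le\phi$, and the first bound follows from Jensen's inequality.

For $c_a>1$, we show that for each $t>0$ the resonant shifts with $\lambda\ge t$ form a proportion at most $4/t$. Among them choose one at which $|F_{\tau_a}|$ takes its least value $r$. Let $\mathcal C$ be the set of children with $\lambda b_{\tau'}^2\le2b_{\tau'}$ at that shift. Then
\[
\sum_{\tau'\notin\mathcal C}|F_{\tau'}|\le r/2,\qquad\sum_{\tau'\in\mathcal C}|F_{\tau'}|^2\le r^2/t.
\]
So $|\sum_{\mathcal C}F_{\tau'}|\ge r/2$ at all the shifts in question, and \eqref{eq:orth} gives the bound $4/t$. At resonant shifts $\lambda>e^A$. Hence \eqref{eq:res} yields
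\[
\Av_a\,e^{(1-\e)\Delta_a'}\le1+O(\e^{-1}e^{-\e A})\le e^\e.
\]

For the second bound, suppose first that $|F_{\tau_{a+1}}|^2\le\frac12\sum|F_{\tau'}|^2$. Then $\Delta_a^0\le0$ at every shift. Otherwise $e^{\Delta_a^0}\le\min(\phi,e^A)$ at every shift, and
\[
\min(\phi,e^A)^{1/\e}\le1+\e^{-1}(\phi-1)+O_{A,\e}\big((\sqrt\phi-1)^2\big).
\]
By orthogonality, $\Av_a|F_{\tau_a}|\ge\max|F_{\tau'}|$. Hence $\Av_a(\sqrt\phi-1)^2\le2-2\sqrt{1-\omega_a}\le2\omega_a$, and the bound follows.
\end{proof}

By \eqref{eq:DV}, Lemma \ref{lem:step} and \eqref{eq:trunc},
\begin{equation}\label{eq:across}
\sum_a\E\,r_n\big(T(a,2a),T(a+1,2a)\big)\ge(1-\e)\,\E\sum_a\Delta_a'-\e S\ge\Delta-O(\e S).
\end{equation}

\subsection{Marked steps}
Call step $a$ \emph{marked} if $c_a\ge\beta$. This depends only on $\tau_{a+1}$, and each path has at most $S/\beta$ marked steps. At most one step out of a given cap is unmarked. If there is one, all the other steps out of that cap have $c_a\ge\log(1/\beta)$. Define
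\begin{gather*}
s_a=\max(1,\Delta'_a)\,\Id_{a\text{ marked and branching}},\qquad x_a=\sum_{e<a}s_e,\\
d_a=\big(A+\min(c_a,\kappa S)\big)\Id_{a\text{ marked}}.
\end{gather*}
Then $s_a\le d_a\le H$ and $\sum_ad_a\ll_{A,\beta}S$. At a marked step, $\Delta_a'\le s_a+A$. Given $\vartheta\in[0,W)$, call step $a$ \emph{late} if it is marked and $x_a>\vartheta$.

\begin{lemma}\label{lem:late}
For each $\vartheta\in[0,W)$ we have $\E\sum_{a\text{ late}}\Delta'_a\ge\Delta-O(\e S)$.
\end{lemma}

\begin{proof}
Let $\cQ$ be the set of steps that are not late. Let $\cQ^+\supset\cQ$ be the set of $a$ such that $x_a\le\vartheta$ or some step out of $\tau_a$ is unmarked. Whether $a\in\cQ^+$ is determined by $z$ and $\tau_a$.

At a cap with an unmarked step, the probability of branching is at most twice the probability of avoiding that step. A path avoids such a step at most $S/\log(1/\beta)$ times. So the expected number of branching steps in $\cQ^+$ is at most
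\[
N_0=\frac{2S}{\log(1/\beta)}+W+1.
\]
Consequently $\E\sum_\cQ\omega_a\le N_0$. Unmarked steps have $\Delta'_a\le A$, so the branching steps contribute at most $AN_0+W+H$ to $\E\sum_\cQ\Delta'_a$.

The other steps contribute $\E\sum_\cQ\Delta_a^0$. Let $\cQ_j$ consist of the unmarked steps and the first $j$ marked steps. It depends only on $\sigma$, and $\cQ=\cQ_j$ for some $0\le j\le S/\beta$. For fixed $\sigma$, the function
\[
h_j=\exp\sum_{a\in\cQ_j}(\Delta_a^0/\e-C_1\omega_a)
\]
has average at most one on each coset of $T(n,2n)$. Indeed, apply $\Av_0,\Av_1,\dots$ in turn and use Lemma \ref{lem:step}. The shifts in $\Av_a$ preserve $\omega_a$ and all the terms with index larger than $a$. By \eqref{eq:DV}, $\E\log\sum_jh_j\le R+\log(1+S/\beta)\le8S$. Hence $\E\sum_\cQ\Delta_a^0\le8\e S+C_1N_0$.

If $\beta$ is small, we conclude that $\E\sum_\cQ\Delta'_a\le O(\e S)$. The lemma follows from \eqref{eq:trunc}.
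\end{proof}

For $0\le e\le a<n$ define
\[
\rho_{e,a}=r_e\big(T(a,a+e),\,T(a+1,a+e)\big).
\]
By \eqref{eq:tubes} these subgroups are determined by $\tau_e$. For fixed $e$ they form a chain inside $T(n,2n)$. The chain rule and convexity give
\begin{equation}\label{eq:rhosum}
\sum_{a\ge e}\E[\rho_{e,a}\mid\tau_e]\le\E[R_\sigma\mid\tau_e],
\end{equation}
and each term on the left is nonnegative. For $e<a$ put
\[
m_{e,a}=\min\big((\rho_{e+1,a})_+,\,s_a\big),\qquad\gamma_{e,a}=(m_{e,a}+1/\delta)\,\Id_{\rho_{e+1,a}\ge\delta}.
\]
Call the pair $(e,a)$ \emph{close} if $e<a$ and $x_{a+1}-x_e\le W+2H$. The next lemma says that the interference $\Gamma$ is visible in the variables $\rho_{e+1,a}$ for close pairs.

\begin{lemma}\label{lem:account}
We have $\displaystyle\Gamma\le\frac1W\,\E\sum_{(e,a)\text{ close}}s_e\gamma_{e,a}+O(\e S)$.
\end{lemma}

\begin{proof}
Fix caps $\tau\supset\tau^+$, where $\tau$ has depth $e+1$. Condition on $\tau_{e+1}=\tau$, but not on the rest of the random path. For each marked step $a$ on the fixed path from $\tau$ to $\tau^+$, consider the function of $z$
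\[
h_a=\exp\big((1-\e)\Delta_a'-\gamma_{e,a}-\e c_a-2\delta\big),
\]
which we take to be zero where $\Delta'_a=-\infty$. It is invariant under $T_\tau(a,a+e+1)$. Its conditional expectation given $z+T_\tau(a+1,a+e+1)$ is $\Av_a(e^\rho h_a)$, where $\rho=\rho_{e+1,a}$. Considering separately the cases $\rho<\delta$, $m_{e,a}=\rho$ and $m_{e,a}=s_a$, we find
\[
e^{\rho-\gamma_{e,a}}e^{(1-\e)\Delta'_a}\le e^\delta e^{(1-\e)\Delta'_a}+e^{A-1/\delta}e^\rho.
\]
We have $\Av_ae^\rho=1$ and $e^{A-1/\delta}\le\delta$. So Lemma \ref{lem:step} gives $\Av_a(e^\rho h_a)\le1$. The ratio $g_{\tau^+}/g_\tau$ is invariant under $T_\tau(n,n+e+1)$. Taking conditional expectations for increasing $a$, we obtain
\begin{equation}\label{eq:super}
\E\Big[\frac{g_{\tau^+}}{g_\tau}\prod_ah_a\Bigm|\tau_{e+1}=\tau\Big]\le\E\Big[\frac{g_{\tau^+}}{g_\tau}\Bigm|\tau_{e+1}=\tau\Big].
\end{equation}

Return to the random path, and put $i_a=\log(p_a\,g_{\tau_a}/g_{\tau_{a+1}})$. Then $\E\sum_ai_a=\Delta-\Gamma$. Fix $j<j'\le S/\beta$, and let $e,e'$ be the $j$-th and $j'$-th marked steps. Consider the random variable
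\begin{equation}\label{eq:Y}
\exp\Big(-\sum_{e<a\le e'}i_a\Big)\prod_{\substack{e<a\le e'\\a\text{ marked}}}h_a,
\end{equation}
taken to be zero if there are fewer than $j'$ marked steps. The possible values of $\tau_{e+1}$ are disjoint caps, and so are those of $\tau_{e'+1}$. The factors $p_a$ in \eqref{eq:Y} cancel the probability of reaching $\tau_{e'+1}$ from $\tau_{e+1}$. Summing \eqref{eq:super} therefore shows that \eqref{eq:Y} has expectation at most one. For the same reason, $\exp(-\sum i_a)$ has expectation at most one when the sum is over $a\le e$, over $a>e'$, or over all $a$. Let $Y$ be one plus the sum of all these variables, over all $j,j'$. Then $\E\log Y\ll\log(S/\beta)$.

Given $\vartheta$, call step $e$ a \emph{cut} if $[x_e,x_{e+1})$ meets $\vartheta+W\Z$. Cuts are marked, and there are $O_{A,\beta}(1)$ of them. The late steps are the marked steps after the first cut. Divide them into blocks $(e,e']$, where $e$ is a cut and $e'$ is the next cut, or the last marked step if there is no next cut. For $a$ in such a block, $(e,a)$ is close. Bound \eqref{eq:Y} by $Y$ for each block, take logarithms and add. This gives
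\[
(1-\e)\sum_{a\text{ late}}\Delta'_a\le\sum_{\substack{(e,a)\text{ close}\\e\text{ a cut}}}\gamma_{e,a}+\sum_ai_a+3\e S+O_{A,\beta}(\log Y).
\]
If $\vartheta$ is uniform in $[0,W)$, then $e$ is a cut with probability $s_e/W$. Take expectations, average over $\vartheta$, and apply Lemma \ref{lem:late}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dec}}
Fix $e<a$, and condition on $\tau_e$ and on the plane $z+T(a+1,a+e+1)$. In the coordinates of Lemma \ref{lem:plane}, let $w$ be the point containing $z$, and let $y$ be the label of $\tau_{e+1}$. Then
\[
\rho=\rho_{e,a},\qquad\rho'=\rho_{e+1,a}.
\]
We apply Lemma \ref{lem:local} with $s=s_e$, $m=m_{e,a}$, $X=X_{e+a}$ and $d(y)=d_e$. For children containing no member of $\Sigma$ we set $d=1$.

Hypothesis (1) follows from \eqref{eq:res}, since $s_e>A$ only at resonant steps. Hypothesis (2) is clear. To check (3), put $b=e+a$ and note that $a_b\le a$. The coset $z+T(a_b,b+1)$ lies in the line $\ell$, and its $q$ cosets of $T(a_b,b)$ lie in different points of $\ell$. Given $\sigma$ and $z+T(a_b,b+1)$, each of them has probability $e^{X_b}/q$. This implies (3).

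Let $\cI_{e,a}$ and $\Pi_{e,a}$ be the averages of $\cI$ and $\Pi$ over the conditioning. Writing $\mathbf H$ for Shannon entropy, the average of $\E Z_1$ is
\[
\mathbf H\big(\tau_{e+1}\bigm|\tau_e,\,z+T(a+1,a+e+1)\big)-\mathbf H\big(\tau_{e+1}\bigm|\tau_e,\,z+T(a,a+e)\big).
\]
This telescopes in $a$, so its sum over all pairs is at most $\mathbf H(\sigma)\le S$. By \eqref{eq:rho}, the average of $\E Z_2-\E Z_1$ is $\E\rho_{e,a}-\E\rho_{e+1,a}$. This telescopes in $e$, so by \eqref{eq:rhosum} its sum over all pairs is at most $R$. Therefore
\[
\sum_{e<a}\cI_{e,a}\le9S.
\]
Since $d_e$ is determined by $\tau_{e+1}$, \eqref{eq:tail} and \eqref{eq:rhosum} give
\[
\sum_{e<a}\Pi_{e,a}\ll_\delta\E\Big[R_\sigma\sum_ed_e\Big]\ll_{A,\beta}S^2.
\]
Call $(e,a)$ \emph{bad} if the event $\cB$ occurs. By Lemma \ref{lem:local},
\begin{equation}\label{eq:bad}
\E\sum_{(e,a)\text{ bad}}s_e\gamma_{e,a}\le O_{A,\beta,\delta}(\eta S^2)+O_{A,\delta,\eta}(HS)\le\e WS,
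\end{equation}
provided that $\eta$ is small, then $\kappa$ is small, and then $M_0$ is large.

We may assume $\eta\le\delta/5$. If $(e,a)$ is not bad, then, since $m_{e,a}\le s_a$,
\begin{equation}\label{eq:good}
(4-\eta)\,s_e\gamma_{e,a}\le(s_e+s_a)(X_{e+a}-1)_+.
\end{equation}

For $t\in[0,W+2H]$, say that $(e,a)$ is \emph{matched} if $[x_e+t,x_{e+1}+t]$ meets $[x_a,x_{a+1}]$. A close pair is matched for a set of $t$ of measure $s_e+s_a$. If $(e,a)$ and $(e',a')$ are both matched, with $e<e'$ and $a>a'$, then
\[
x_a\le x_{e+1}+t\le x_{e'}+t\le x_{a'+1}\le x_a.
\]
This determines $t$. So for all but finitely many $t$, the matched pairs have distinct sums $e+a$. Integrating in $t$, we get
\begin{equation}\label{eq:match}
\sum_{(e,a)\text{ close}}(s_e+s_a)(X_{e+a}-1)_+\le(W+2H)\sum_b(X_b-1)_+.
\end{equation}
Now combine Lemma \ref{lem:account} with \eqref{eq:bad}, \eqref{eq:good}, \eqref{eq:match} and \eqref{eq:tail}. Since $H\le\e W$, $\Gamma\le S$ and $R\le7S$, we obtain
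\[
\sum_b\E X_b\ge4\Gamma-O(\e S).
\]
Together with \eqref{eq:chain} and \eqref{eq:across}, this proves \eqref{eq:goal}. \qed

\section{The second key estimate}\label{sec:second}

In this section $F$ is a finite sum of terms $a_t\,\chi(z\cdot(t,\psi(t)))$ with $t\in\Z_q$. For any cap $\tau$, let $F_\tau$ be the sum of the terms with $t\in\tau$. Suppose that all the $t$ lie in a family $\Sigma$ of at most $M$ caps of depth $n$. Fix $n'\ge n$, and take $N=2n'$ in the definition of $G$. For $a\ge n$ and $\sigma\in\Sigma$ put
\[
g_{a,\sigma}=\sum_{\sigma'\subset\sigma\text{ of depth }a}|F_{\sigma'}|^2,\qquad g_a=\sum_\sigma g_{a,\sigma}.
\]

\begin{definition}
The caps $\tau_1,\dots,\tau_r$ form a \emph{comb} if, for each $i<r$, the caps $\tau_{i+1},\dots,\tau_r$ all lie in one cap $\tau_i^*\ne\tau_i$ of the same depth as $\tau_i$.
\end{definition}

\begin{proposition}\label{prop:second}
For all $\kappa,B>0$ there are $r$ and $M_0$ such that the following holds for $M\ge M_0$. Let $\tau_1,\dots,\tau_r$ be a comb of caps of depth at most $n$. Then there are functions $\widetilde F_\sigma$ adapted to $\sigma$, with $|\widetilde F_\sigma|\le|F_\sigma|$, such that outside a subset of $G$ of measure at most $M^{-B}$:
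\begin{enumerate}
\item $(\widetilde F_\sigma)$ has degree at most $M^\kappa$;
\item $\min_i|F_{\tau_i}-\widetilde F_{\tau_i}|\le M^3g_{n'}^{1/2}$, where $\widetilde F_\tau=\sum_{\sigma\subset\tau}\widetilde F_\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose an integer $k>(B+2)/\kappa$, and put $\Lambda=M^{1/k}/2$. For $n\le a<n'$ let $\phi_{a,\sigma}=g_{a,\sigma}/g_{a+1,\sigma}$, with $0/0=1$. This function is invariant under $T_\sigma(a,a+n)$, and $\Av_a\phi_{a,\sigma}=1$ by \eqref{eq:orth}. Suppressing the indices, put $\zeta=\Av_a(\phi-\Lambda)_+\in[0,1]$, and factor $\phi=\phi'\phi''$ with
\[
\phi'=\frac{\min(\phi,\Lambda)}{1-\zeta/2},\qquad\phi''=(1-\zeta/2)\max(1,\phi/\Lambda).
\]
Then $\phi'\le M^{1/k}$ and $\Av_a\phi'\le1$. Define $\widetilde F_\sigma=F_\sigma$ where $\prod_a\phi'_{a,\sigma}\ge M^2$, and $\widetilde F_\sigma=0$ elsewhere.

\medskip

\emph{Proof of (1).}
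Fix a cap $\tau$ of depth $e<n$. Reveal the cosets $z+T_\tau(a,a+e)$ of a uniform $z\in G$ in the order $a=n',n'-1,\dots,n$. For each child $\tau'$, the sequence
\[
X_a(\tau')=\sum_{\sigma\subset\tau'}\ \prod_{a\le b<n'}\phi'_{b,\sigma}
\]
is a supermartingale, and $X_a\le M^{1/k}X_{a+1}$. By Lemma \ref{lem:plane}, inside a plane $X_a(\tau')$ is a function of $u+yv$. Hence, given the past, these variables are pairwise independent.

For $0\le i\le k$ put
\[
Y_{i,a}=\sum_{\tau'}\min\big(1,M^{-1-i/k}X_a(\tau')\big),\qquad L_i=\frac{i+1}{k+1}M^\kappa.
\]
Initially $Y_{i,n'}\le1<L_0$. If the degree condition fails at $\tau$, then every $Y_i$ reaches $L_i$. Since $Y_{i+1,a}\le Y_{i,a+1}$, we have $Y_{i+1}<L_i$ up to and including the first time at which $Y_i\ge L_i$.

From that time on, $Y_{i+1}$ is a sum of $[0,1]$-valued supermartingales whose martingale parts are orthogonal. The martingale part of each has variance at most twice its starting value. (Apply the function $2x-x^2$, which is increasing on $[0,1]$.) By Kolmogorov's inequality, $Y_{i+1}$ goes on to reach $L_{i+1}$ with conditional probability at most $2(k+1)^2M^{-\kappa}$. So the degree condition fails at $\tau$ with probability $O_k(M^{-k\kappa})$. Fewer than $M$ caps have two or more children containing members of $\Sigma$. Thus (1) fails on a set of measure $O_k(M^{-B-1})$.

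\medskip

\emph{Proof of (2).}
Fix $\tau=\tau_i$, of depth $e$, and put $Y_a=\sum_{\sigma\subset\tau}\prod_{a\le b<n'}\phi''_{b,\sigma}$. Write
\[
Y_a=Y_{a+1}-d_a+u_a,\qquad d_a=\sum_{\sigma\subset\tau}\frac{\zeta_{a,\sigma}}2\prod_{a<b<n'}\phi''_{b,\sigma}.
\]
Then $Y_{n'}\le M$, $0\le d_a\le Y_{a+1}$, $u_a\ge0$ and $\Av_au_a\le2d_a/\Lambda$. Let
\[
V_{i,a}=\min(1,u_a/M)\,\Id_{\{\sum_{b>a}u_b<M\}}.
\]
This function is invariant under $T_\tau(a,a+e)$. The sum of $d_a$, over those $a$ for which the indicator equals one, is at most $2M$. Hence, pointwise,
\begin{equation}\label{eq:V}
\sum_aV_{i,a}\le2,\qquad\sum_a\Av_aV_{i,a}\le4/\Lambda.
\end{equation}
If $\sum_aV_{i,a}<1$, then $\sum_au_a<M$ and $Y_n\le2M$. In that case $|F_\sigma-\widetilde F_\sigma|^2\le2M^3g_{n',\sigma}$ for every $\sigma\subset\tau$, and (2) holds. So (2) fails on a set of measure at most
\begin{equation}\label{eq:prod}
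\int\sum_{a_1,\dots,a_r}\ \prod_{i=1}^rV_{i,a_i}.
\end{equation}

Take $r=l^2$. Each tuple $(a_i)$ has $l$ distinct entries or $l$ equal entries. We sum over the other entries by the first bound in \eqref{eq:V}. It remains to estimate $O_l(1)$ sums involving $l$ caps, and these caps still form a comb.

Suppose that the $l$ entries are distinct and in a prescribed order. Let $a$ be the smallest. The shifts in $\Av_a$ preserve the other factors, so we may replace $V_{i,a}$ by $\Av_aV_{i,a}$ and sum over $a$ by \eqref{eq:V}. Repeating this gives the bound $(4/\Lambda)^l$.

Suppose that the $l$ entries equal $a$. Let $\tau=\tau_i$ be the first of the $l$ caps, let $e$ be its depth, and let $\tau^*=\tau_i^*$. Write $|y_\tau-y_{\tau^*}|_q=q^{-c}$, where $c<e$. The vectors
\[
jq^{-a-c-1}(-y_{\tau^*},1),\qquad0\le j<q,
\]
lie in $T_{\tau^*}(a,a+e)$, so they preserve the other factors. They also represent the cosets of $T_\tau(a,a+e)$ in $T_\tau(a+1,a+e)$. Averaging over them replaces $V_{i,a}$ by $\Av_aV_{i,a}\le4/\Lambda$. Remove $l-1$ factors in this way, and sum the last one over $a$. We again get the bound $(4/\Lambda)^l$.

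Thus \eqref{eq:prod} is $O_l(M^{-l/k})$, and it suffices to take $l>k(B+1)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

By H\"older's inequality we may assume $6\le p<10$. In this section all constants may depend on $p$. Let $P=P(Q,m)$, and let $D$ be the best constant in \eqref{eq:main} for this finite set. We assume that $D$ is large and derive a contradiction.

Call $h$ \emph{admissible} if it has spectrum in $P$ and $\|h\|_2\le1$. Choose an admissible $f$ with $\|f\|_p=D$. Then $\|f\|_2=1$, and the Euler--Lagrange equation reads
\begin{equation}\label{eq:EL}
\int h\bar f|f|^{p-2}=D^p\int h\bar f\qquad\text{for all admissible }h.
\end{equation}
For $\tau\subset P$, let $h_\tau$ be the part of $h$ with frequencies in $\tau$. We call $\mu(\tau)=\|f_\tau\|_2^2$ the \emph{mass} of $\tau$. By \eqref{eq:EL} and H\"older's inequality,
\begin{equation}\label{eq:lower}
\|f_\tau\|_p\ge\mu(\tau)D.
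\end{equation}
In particular, a single frequency has mass at most $D^{-2}$.

\subsection{Choice of the prime}
Suppose first that $Q$ is positive definite. Since $|P|>4$, the set $P$ contains three pairwise nonproportional points, and so $Q/m$ has rational coefficients. It is then a multiple of the norm form on a lattice in an imaginary quadratic field $\mathbb K$. Dividing by one of the points, we get an additive embedding $\xi\mapsto x$ of $\Z^2$ in $\mathbb K$ with $x\bar x=1$ on $P$. For each prime $q$ that splits in $\mathbb K$, fix an embedding $\mathbb K\subset\Q_q$. The map $\xi\mapsto(x,\bar x)$ embeds $\Z^2$ additively in $\Q_q^2$, and sends $P$ into the hyperbola $\{(x,1/x)\}$.

For $Q=\xi_1\xi_2$ we use $(x,\bar x)=(\xi_1,\xi_2/m)$, and we regard every prime as split. In both cases, two points of $P$ with the same $|x|_q$ for all split $q$ have as their ratio one of at most six units.

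The Fourier projection to a subgroup of $\Z^2$ is a conditional expectation. So Burkholder's theorem \cite{Bur66} has the following consequence. Let $(H_j)$ be a decreasing sequence of subgroups. Then a Fourier multiplier that takes a constant value in $\{0,\pm1\}$ on each $H_j\setminus H_{j+1}$, and vanishes elsewhere, has norm $O(1)$ on $L^p$. Taking random signs, we get
\[
\|h\|_p\ll\Big(\sum_j\|h_{\{|x|_q=q^j\}}\|_p^2\Big)^{1/2}
\]
for admissible $h$ and split $q$. Suppose that $|x|_q$ is constant on the spectrum of $f$ for all split $q>q_0$. Applying the last inequality at each split $q\le q_0$, we reduce to sums of at most six terms, and we get $D\ll_{q_0}1$.

We may therefore fix a split odd prime $q$ such that $|x|_q$ is not constant on the spectrum of $f$, and such that $q\to\infty$ as $D\to\infty$. No constant below depends on $q$.

We identify a frequency in $P$ with $x\in\Q_q^\times$. A \emph{disc of level $n\ge1$} is a coset of $1+q^n\Z_q$ in $\Q_q^\times$. We say that $h$ is \emph{$\theta$-light at level $n$} if $\|h_\tau\|_2^2\le\theta$ for every disc $\tau$ of level $n$.

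\subsection{Cone projections and overlaps}

\begin{lemma}\label{lem:flat}
If $h$ is admissible and $\theta$-light at level $n$, where $\theta\le1$, then
\[
\Big\|\sum_{\tau\text{ of level }n}|h_\tau|^2\Big\|_{p/2}\ll1+\theta^{1/8}D^2.
\]
\end{lemma}

\begin{proof}
For $x_0\in\tau$ put $B(a,b)=\{(u,v):|u|_q\le q^{-a},\ |u+x_0^2v|_q\le q^{-b}\}$. The nonzero frequencies of $|h_\tau|^2$ lie in the cone
\[
\{u\ne0,\ |u+x_0^2v|_q\le q^{-n}|u|_q\}=\bigcup_{a\in\Z}B(a,a+n)\setminus B(a+1,a+n).
\]
The subgroups on the right form a chain, so the Fourier projection $\mathcal P_\tau$ to this cone has norm $O(1)$ on $L^p$. The cones of $\tau$ and $\tau'$ are disjoint unless $\tau'=\pm\tau$. Hence $(k_\tau)\mapsto\sum\mathcal P_\tau k_\tau$ is bounded from $\ell^2(L^2)$ to $L^2$, and from $\ell^1(L^p)$ to $L^p$. By interpolation it is bounded from $\ell^s(L^{p/2})$ to $L^{p/2}$, where $1/s=1-1/(p-2)$.

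Apply this to $k_\tau=|h_\tau|^2$. The zero frequencies contribute at most $1$. The others contribute
\[
\ll D^2\Big(\sum_\tau\|h_\tau\|_2^{2s}\Big)^{1/s}\le D^2\theta^{1/(p-2)}.\qedhere
\]
\end{proof}

Define the \emph{overlap} of two admissible functions by
\[
\ov(h,h')=D^{-1}\big\|\min(|h|,|h'|)\big\|_p.
\]
It is subadditive in each argument, and $\ov(h,h')\le\|h\|_2$. We say that $h$ and $h'$ are \emph{separated} if all values of $|x|_q$ on the spectrum of one are smaller than all values of $|x|_q$ on the spectrum of the other.

\begin{lemma}\label{lem:sep}
Let $h,h'$ be admissible. Then $\ov(h,h')\ll L(D^{-2}+\theta^{1/8})^{1/p}$ in each of the following cases.
\begin{enumerate}
\item The spectrum of $h$ lies in $L$ discs of level $n$, and $h'$ is $\theta$-light at level $n$.
\item The spectrum of $h$ lies in $L$ discs of level $n$, the functions are separated, and $h'$ is $\theta$-light at level $2n$.
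\item $L=1$, the functions are separated, and $h'$ is $\theta$-light at level $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By subadditivity we may assume $L=1$. We will find a subgroup $H$ that contains the spectrum of $|h|^2$, with the following property. If $x,x'$ are frequencies of $h'$ and the chord $(u,v)=(x-x',1/x-1/x')$ lies in $H$, then $x,x'$ lie in one disc $\tau$ of the level at which $h'$ is light. Since $|h|^{p-2}$ also has spectrum in $H$, it follows that
\[
\int|h|^{p-2}|h'|^2=\int|h|^{p-2}\sum_\tau|h'_\tau|^2.
\]
H\"older's inequality and Lemma \ref{lem:flat} then give the result.

In cases (1) and (2), rescale so that the disc of $h$ is $1+q^n\Z_q$. Take
\[
H=\{(u,v):|u|_q\le q^{-n},\ |u+v|_q\le q^{-2n}\}.
\]
For a nonzero chord in $H$ we have $|x-x'|_q^2/|xx'|_q=|uv|_q\le q^{-2n}$. So $x,x'$ lie in one disc of level $n$. In case (2) we also have $|x|_q\ne1$, and hence $|u|_q\ne|v|_q$. Then both are at most $q^{-2n}$, and $x,x'$ lie in one disc of level $2n$.

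In case (3), after exchanging $x$ and $1/x$ if necessary, there is $c$ such that $|x|_q\le c$ on the spectrum of $h$ and $|x|_q>c$ on that of $h'$. Take $H=\{|u|_q\le c\}$.
\end{proof}

By the choice of $q$, we can write $f=f'+f''$ with $f',f''$ separated and $0<\|f'\|_2\le\|f''\|_2$. Put $h_0=f'/\|f'\|_2$.

\begin{lemma}\label{lem:cut}
We have $\ov(h_0,f'')\ge c_0$ for some constant $c_0>0$.
\end{lemma}

\begin{proof}
The spectrum of $f''$ lies in a subgroup that misses the spectrum of $f'$. Hence $\int f'\overline{f''}|f''|^{p-2}=0$. Pointwise,
\[
\big|f'\bar f|f|^{p-2}-f'\overline{f''}|f''|^{p-2}\big|\le|f'|^p+O\big(|f'|^2|f''|^{p-2}+|f'|^{p-1}|f''|\big).
\]
With $b=\|f'\|_2^2\le1/2$, equation \eqref{eq:EL} therefore gives
\[
bD^p\le b^{p/2}D^p+O(b)\int\min(|h_0|,|f''|)\,(|h_0|+|f''|)^{p-1}.
\]
The first term on the right is at most $bD^p/2$. By H\"older's inequality, the integral is $O(\ov(h_0,f'')D^p)$.
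\end{proof}

\subsection{Regularity of the extremizer}
Let $\mu_n(\theta)$ be the total mass of those discs of level $n$ that have mass at least $\theta$. It is nonincreasing in $n$ and in $\theta$.

\begin{proposition}\label{prop:reg}
\begin{enumerate}
\item If $D$ is large, then some disc of level $1$ has mass at least $c_1$, where $0<c_1<1/2$ is a constant.
\item For each $\e>0$ there is $C_\e\ge1$ such that, if $0<\theta\le1/2$ and $D$ is large in terms of $\e$ and $\theta$, then for every $n\ge1$
\[
\mu_n(\theta)\ge\e\quad\Longrightarrow\quad\mu_{4n}(\theta^{C_\e})\ge1-\e.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:cut} and Lemma \ref{lem:sep}(3), $f''$ is not $c_1$-light at level $1$ when $c_1$ is small. This proves (1).

We first prove (2) with $n$ in place of $4n$. Let $\e_1$ be small in terms of $\e$, let $K$ be large in terms of $\e_1$, and put $\theta_i=\theta^{K^i}$. For some $0\le i\le\e_1^{-2}$, the discs of level $n$ with mass in $[\theta_{i+1},\theta_i)$ have total mass at most $\e_1^2$. Write $f=f_1+f_2+f_3$, where $f_2$ comes from these discs, $f_1$ from the heavier ones and $f_3$ from the lighter ones. Lemma \ref{lem:sep}(1), with $L\le1/\theta_i$, gives $\ov(f_1,f_3)\le\e_1$. Since
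\[
|f|\le\max(|f_1|,|f_3|)+\min(|f_1|,|f_3|)+|f_2|,
\]
we obtain
\[
1\le\big(\|f_1\|_2^p+\|f_3\|_2^p\big)^{1/p}+2\e_1.
\]
We have $\|f_1\|_2^2\ge\e$. If also $\|f_3\|_2^2\ge\e$, then the right side is at most $(1-\e)^{1/2-1/p}+2\e_1<1$. So $\mu_n(\theta_{i+1})=1-\|f_3\|_2^2\ge1-\e$.

Now we pass from $n$ to $4n$. By what we have just proved, there is a partial sum $f''_1$ of $f''$ whose spectrum lies in $\theta^{-C}$ discs of level $n$, with $\|f''-f_1''\|_2\le c_0/4$. Here $C$, and $C',C''$ below, depend only on $\e$. We have $\ov(h_0,f''_1)\ge3c_0/4$.

Discard from $h_0$ the discs $\tau$ of level $2n$ with $\|(h_0)_\tau\|_2^2<\theta^{C'}$. The spectrum of the remainder $h_1$ lies in $\theta^{-C'}$ discs of level $2n$. If $C'$ is large, Lemma \ref{lem:sep}(2) gives $\ov(h_1,f_1'')\ge c_0/2$. By Lemma \ref{lem:sep}(2) again, the part of $f''_1$ on discs of level $4n$ and mass less than $\theta^{C''}$ has overlap at most $c_0/4$ with $h_1$. Hence $\mu_{4n}(\theta^{C''})\ge c_0^2/16$. Apply the first step at level $4n$ to conclude.
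\end{proof}

Fix a disc $x_0(1+q\Z_q)$ of mass at least $c_1$, and let $f_0$ be the part of $f$ in it. By \eqref{eq:lower}, $\|f_0\|_p\ge c_1D$. On this disc write $x=x_0(1+qt)$, and take $\psi(t)=t^2/(1+qt)$. Then
\begin{equation}\label{eq:affine}
(t,\psi(t))=\Big(\frac{x/x_0-1}q,\ \frac{x/x_0+x_0\bar x-2}{q^2}\Big)
\end{equation}
is an affine function of the frequency. Caps of depth $n$ correspond to discs of level $n+1$.

\begin{corollary}\label{cor:window}
Let $0<\e,\theta\le c_1$, and let $D$ be large in terms of $\e,\theta$. There is $n=n(\e,\theta)$, nonincreasing in $\theta$, with the following property. Apart from a set of mass at most $2\e$, each frequency of $f_0$ lies in a cap of depth $n$ and mass less than $\theta$, and in a cap of depth $2n$ and mass at least $\theta^{C_\e}$.
\end{corollary}

\begin{proof}
Let $n\ge1$ be the largest integer with $\mu_n(\theta)\ge\e$. It exists by Proposition \ref{prop:reg}(1), and because single frequencies have mass at most $D^{-2}$. Then $\mu_{n+1}(\theta)<\e$, while $\mu_{2n+1}(\theta^{C_\e})\ge\mu_{4n}(\theta^{C_\e})\ge1-\e$.
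\end{proof}

\begin{lemma}\label{lem:comb}
For each $r$ there is $c(r)>0$ such that the following holds when $D$ is large in terms of $r$. If $F$ is a partial sum of $f_0$ with $\|F\|_p\ge c_1D/2$, then there is a comb $\tau_1,\dots,\tau_r$ with
\[
\big\|\min_i|F_{\tau_i}|\big\|_p\ge c(r)D.
\]
\end{lemma}

\begin{proof}
For $r=1$ take $\tau_1=\Z_q$. Suppose that we have such a comb of length $r$, with $c=c(r)\le c_1$. Apply Corollary \ref{cor:window} with $\e=c^2/32$ and $\theta^{1/2-1/p}=c/4$. Consider the caps $\sigma$ of depth $n$ that meet $\tau_r$ and have mass in $[\theta^{C_\e},\theta)$. There are at most $L=\theta^{-C_\e}$ of them. They lie inside $\tau_r$, because $\mu(\tau_r)\ge c^2>\theta$. Now
\[
|F_{\tau_r}|\le\Big|F_{\tau_r}-\sum_\sigma F_\sigma\Big|+\max_\sigma|F_\sigma|+L\max_{\sigma\ne\sigma'}\min(|F_\sigma|,|F_{\sigma'}|).
\]
The first term has $L^p$ norm at most $\sqrt{2\e}\,D=cD/4$. The second has norm at most $D(\sum\mu(\sigma)^{p/2})^{1/p}\le cD/4$. So for some $\sigma\ne\sigma'$, the comb $\tau_1,\dots,\tau_{r-1},\sigma,\sigma'$ satisfies the conclusion with $c(r+1)=c/(2L^3)$.
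\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We first fix the parameters. Let
\[
\e=c_1^2/16,\qquad C=C_\e,\qquad c_2=\frac{5-p/2}{16C},\qquad B=p(80C+1).
\]
Let $\kappa$ be given by Theorem \ref{thm:dec} for the loss $M^{c_2/2}$. Let $r$ be given by Proposition \ref{prop:second} for $\kappa$ and $B$. All of these depend only on $p$. Next let $M$ be large, and put $\theta=M^{-1/C}$. Finally suppose that $D$ is large in terms of $M$. In particular $q\ge M$.

Apply Corollary \ref{cor:window} twice, to get $n=n(\e,\theta)$ and $n'=n(\e,M^{-80})\ge n$. Remove the two exceptional sets of frequencies from $f_0$, and call the result $F$. We have removed mass at most $4\e$, so $\|F\|_p\ge c_1D/2$. The spectrum of $F$ lies in at most $M$ caps $\sigma$ of depth $n$, each with $1/M\le\mu(\sigma)<\theta$. It also lies in at most $M^{80C}$ caps of depth $2n'$. With $g_a$ as in Section \ref{sec:second}, Lemma \ref{lem:flat} gives
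\begin{equation}\label{eq:gsmall}
\|g_n^{1/2}\|_p\ll\theta^{1/16}D,\qquad\|g_{n'}^{1/2}\|_p\ll M^{-5}D.
\end{equation}
Let $\tau_1,\dots,\tau_r$ be the comb given by Lemma \ref{lem:comb}. Its caps meet the spectrum of $F$ and have mass at least $c(r)^2>\theta$. So they have depth less than $n$. We will show that for some $c_3>0$ depending only on $p$,
\begin{equation}\label{eq:final}
\big\|\min_i|F_{\tau_i}|\big\|_p\ll M^{-c_3}D.
\end{equation}
For large $M$ this contradicts Lemma \ref{lem:comb}.

Let $G=(q^{-2n'}\Z_q/\Z_q)^2$. Extend $F$ and its partial sums to $\T^2\times G$ by
\[
F(\mathbf x,z)=\sum_\xi\widehat F(\xi)\,e^{2\pi i\xi\cdot\mathbf x}\,\chi\big(z\cdot(t_\xi,\psi(t_\xi))\big).
\]
For fixed $z$, by \eqref{eq:affine}, the last factor is a unimodular constant times a character of $\xi\in\Z^2$. It therefore acts on all partial sums as one and the same translation of $\T^2$. So the norms above are unchanged when computed on $\T^2\times G$.

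Apply Proposition \ref{prop:second} for each $\mathbf x$, and let $U\subset\T^2\times G$ be the set on which its two conclusions hold. The construction is explicit, so everything is measurable. For a cap $\sigma'$ of depth $2n'$, the modulus $|F_{\sigma'}|$ does not depend on $z$. Hence
\begin{equation}\label{eq:offU}
\|F_{\tau_1}\|_{L^p(U^c)}\le M^{-B/p}\sum_{\sigma'}\|F_{\sigma'}\|_p\le D/M.
\end{equation}
On $U$ we have
\begin{equation}\label{eq:onU}
\min_i|F_{\tau_i}|\le M^3g_{n'}^{1/2}+\max_i|\widetilde F_{\tau_i}|.
\end{equation}

Fix $\tau=\tau_i$. For dyadic $\lambda$, let $F_\sigma^\lambda$ be the restriction of $\widetilde F_\sigma$ to the set where $\lambda/2<|\widetilde F_\sigma|^2/\mu(\sigma)\le\lambda$. It is adapted to $\sigma$. Put
\[
F^\lambda=\sum_{\sigma\subset\tau}F_\sigma^\lambda,\qquad g^\lambda=\sum_{\sigma\subset\tau}|F^\lambda_\sigma|^2\le\min(\lambda,g_n).
\]
Let $U_\lambda$ be the part of $U$ where $|F^\lambda|^2>\theta^{-1/16}g_n$. At each point, the terms with $|\widetilde F_\sigma|\ge g_n^{1/2}/M$ belong to $O(\log M)$ values of $\lambda$. Therefore, on $U$,
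\begin{equation}\label{eq:split}
|\widetilde F_\tau|\ll(\log M)\Big(\theta^{-1/32}g_n^{1/2}+\max_\lambda|F^\lambda|\Id_{U_\lambda}\Big).
\end{equation}
On $U_\lambda$ we have $|F^\lambda|^p\le M^{-c_2}\lambda^{p/2-1}|F^\lambda|^{10}(g^\lambda)^{-4}$. This is where we use $p<10$. Theorem \ref{thm:dec}, applied for each $\mathbf x$, now gives
\begin{align*}
\sum_\lambda\int_{U_\lambda}|F^\lambda|^p&\le M^{-c_2/2}\sum_\lambda\lambda^{p/2-1}\int g^\lambda\\
&\ll M^{-c_2/2}\sum_\sigma\mu(\sigma)^{1-p/2}\|F_\sigma\|_p^p\le M^{-c_2/2}D^p.
\end{align*}
Combining this with \eqref{eq:gsmall}, \eqref{eq:offU}, \eqref{eq:onU} and \eqref{eq:split}, we obtain
\[
\big\|\min_i|F_{\tau_i}|\big\|_p\ll\Big(M^{-1}+r(\log M)\big(\theta^{1/32}+M^{-c_2/(2p)}\big)\Big)D.
\]
This proves \eqref{eq:final}. Hence $D$ is bounded in terms of $p$ alone. \qed

\begin{thebibliography}{DFGGL26}

\bibitem[BB15]{BB15}
E.~Bombieri and J.~Bourgain, \emph{A problem on sums of two squares}, Int. Math. Res. Not. (2015), no.~11, 3343--3407.

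\bibitem[BD15]{BD15}
J.~Bourgain and C.~Demeter, \emph{The proof of the $\ell^2$ decoupling conjecture}, Ann. of Math. (2) \textbf{182} (2015), 351--389.

\bibitem[Big21]{Big21}
K.~D. Biggs, \emph{Efficient congruencing in ellipsephic sets: the quadratic case}, Acta Arith. \textbf{200} (2021), 331--348.

\bibitem[Bou93]{Bou93}
J.~Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations.~I}, Geom. Funct. Anal. \textbf{3} (1993), 107--156.

\bibitem[Bou13]{Bou13}
J.~Bourgain, \emph{Moment inequalities for trigonometric polynomials with spectrum in curved hypersurfaces}, Israel J. Math. \textbf{193} (2013), 441--458.

\bibitem[Bur66]{Bur66}
D.~L. Burkholder, \emph{Martingale transforms}, Ann. Math. Statist. \textbf{37} (1966), 1494--1504.

\bibitem[CDG20]{CDG20}
A.~Chang, J.~de Dios Pont, R.~Greenfeld, A.~Jamneshan, Z.~K. Li and J.~Madrid, \emph{Decoupling for fractal subsets of the parabola}, arXiv:2012.11458.

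\bibitem[CDW26]{CDW26}
A.~Cushman, C.~Demeter and S.~Wu, \emph{Near optimal three-fold additive energy bound for points on convex curves}, arXiv:2608.12316.

\bibitem[Cha03]{Cha03}
M.-C. Chang, \emph{The Erd\H{o}s--Szemer\'edi problem on sum set and product set}, Ann. of Math. (2) \textbf{157} (2003), 939--957.

\bibitem[Coo71]{Coo71}
R.~Cooke, \emph{A Cantor--Lebesgue theorem in two dimensions}, Proc. Amer. Math. Soc. \textbf{30} (1971), 547--550.

\bibitem[DF26]{DF26}
C.~Demeter and Y.~Fu, \emph{Decoupling for AD-regular sets on the parabola}, arXiv:2605.24109.

\bibitem[DFGGL26]{DFGGL26}
Y.~Deng, C.~Fan, S.~Guo, Z.~Guo and Y.~Luo, \emph{Sharp Strichartz estimates on the one-dimensional torus}, arXiv:2609.18670.

\bibitem[GMW24]{GMW24}
L.~Guth, D.~Maldague and H.~Wang, \emph{Improved decoupling for the parabola}, J. Eur. Math. Soc. \textbf{26} (2024), 875--917.

\bibitem[Hoc14]{Hoc14}
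M.~Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. (2) \textbf{180} (2014), 773--822.

\bibitem[KKW13]{KKW13}
M.~Krishnapur, P.~Kurlberg and I.~Wigman, \emph{Nodal length fluctuations for arithmetic random waves}, Ann. of Math. (2) \textbf{177} (2013), 699--737.

\bibitem[Lew26]{Lew26}
M.~Lewko, \emph{A Szemer\'edi--Trotter theorem in arbitrary fields}, arXiv:2609.27023.

\bibitem[LY26]{LY26}
Z.~K. Li and P.-L. Yung, \emph{An improved high-low method for the parabola}, arXiv:2609.33949.

\bibitem[MX26]{MX26}
C.~Miao and R.~Xie, \emph{The Szemer\'edi--Trotter estimate in finite field with its applications}, arXiv:2609.35190.

\bibitem[Orp24]{Orp24}
T.~Orponen, \emph{On the projections of Ahlfors regular sets in the plane}, preprint, 2024.

\bibitem[Woo12]{Woo12}
T.~D. Wooley, \emph{Vinogradov's mean value theorem via efficient congruencing}, Ann. of Math. (2) \textbf{175} (2012), 1575--1627.

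\bibitem[XZ26]{XZ26}
G.~Xie and C.~Zhang, \emph{Sharp bounds for toral eigenfunctions and threefold additive energy on circles}, arXiv:2610.37423.

\bibitem[Zyg74]{Zyg74}
A.~Zygmund, \emph{On Fourier coefficients and transforms of functions of two variables}, Studia Math. \textbf{50} (1974), 189--201.

\end{thebibliography}

\end{document}
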